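\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}\newcommand{\fl}{\mathfrak l}
\newcommand{\CS}{\mathcal S}\newcommand{\CN}{\mathcal N}
\newcommand{\CZ}{\mathcal Z}\newcommand{\CE}{\mathcal E}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Inj}{\mathrm{Inj}}
\newcommand{\tr}{\mathrm{Tr}}\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\ep}{\epsilon}\newcommand{\la}{\lambda}

\begin{document}
\title{The density principle for $p$-adic symmetric spaces: the classical and quasi-split cases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all symmetric spaces of classical groups, over a non-archimedean local field of characteristic zero, on which the regular semi-simple orbital integrals are weakly dense among invariant distributions. The density holds outside four explicit families and fails for every member of these families. We also prove it, with an arbitrary unitary character, for every quasi-split symmetric pair whose root system is reduced. This includes all the pairs occurring in Guo-Jacquet trace formulae.
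\end{abstract}

\tableofcontents

\section{\textbf{Introduction}}

The trace formulae of Guo and Jacquet \cite{Guo} compare periods on two symmetric spaces of inner forms of $GL_{2n}$. As in other comparisons of this kind, test functions are matched through their regular semi-simple orbital integrals \cite{Zh}, while the formulae themselves \cite{CL} also contain singular and spectral terms. One would therefore like these orbital integrals to control all invariant distributions. For a reductive $p$-adic group, this is Harish-Chandra's density theorem \cite{HC}, a central result of the theory built around the local trace formula (see \cite{Ko}). Li \cite{Li} carried that formula over to the tangent spaces of Guo-Jacquet and suggested looking at other pairs.

Rader and Rallis \cite{RR} studied the density for general symmetric spaces and found that it can fail. The positive results known to us concern particular families. For a Galois pair the tangent space is a Lie algebra, so Harish-Chandra's theorem applies (cf. \cite{Ha}). Xue \cite{Xu} treated $GL_n\times GL_n\backslash GL_{2n}$ with a nontrivial quadratic character, and one may consult his paper for related work on the other Guo-Jacquet space. In this paper, we settle the question for all classical groups and for the quasi-split pairs with reduced root system.

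Let $F$ be a non-archimedean local field of characteristic zero. Let $\theta$ be an involution of a reductive $F$-group $G$, with fixed subgroup $H$, and write $\fg=\fh\oplus\fs$. Let $\chi$ be a unitary character of $H(F)$, trivial unless otherwise stated. For $X=G/H$ or $X=\fs$, we say that the \emph{density principle} holds on $X(F)$ if every $(H(F),\chi)$-equivariant distribution kills every test function whose $\chi$-twisted regular semi-simple orbital integrals all vanish.

We call the pair \emph{classical} if $G=\{g\in A: g^*g=1\}$ for a semi-simple $F$-algebra $A$ with an anti-involution $*$, and $\theta$ comes from an involutive automorphism of $A$ commuting with $*$. Thus $G$ is a product of general linear groups over division algebras and of full isometry groups.

\begin{thm}\label{main}
Let $(G,H)$ be a classical pair. The density principle holds on $(G/H)(F)$ if and only if no factor of the pair is the restriction of scalars of one of the following pairs. Here $E$ is a quadratic extension of the base field and $D$ is the quaternion division algebra.

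\textup{(a)} $G$ is a form of $Sp_{4n}$ and $H=\mathrm{Res}_E\,Sp_{2n}$, with $n\ge1$.

\textup{(b)} $G$ is a form of $O_{2n}$ and $H$ is a unitary group in $n\ge4$ variables.

\textup{(c)} $G$ is a form of $O_{4n}$ and $H=GL_n(D)$, with $n\ge2$.

\textup{(d)} $G=Sp_{p+q}(D)$ and $H=Sp_p(D)\times Sp_q(D)$, with $p\ge q\ge3$.

\noindent When it holds on $(G/H)(F)$, it also holds on $\fs(F)$.
\end{thm}

The answer thus depends on the rational form of the pair. We call a pair \emph{quasi-split} if the centraliser in $\fg$ of a Cartan subspace of $\fs$ is abelian. This is a condition over $\bar F$.

\begin{thm}\label{qs}
Let $G$ be connected and $(G,H)$ quasi-split, with reduced restricted root system. For every unitary character $\chi$, the density principle holds on $(G/H)(F)$ and on $\fs(F)$.
\end{thm}

Both pairs of \cite{Li} satisfy these hypotheses. Consequently every equivariant distribution on them depends only on regular semi-simple orbital integrals, including at the split places, where the character is trivial. The reducedness cannot be dropped (Remark \ref{sl3}). We do not treat the exceptional pairs which are not quasi-split, nor, outside Theorem \ref{qs}, groups which are merely isogenous to classical ones.

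The paper is arranged as follows. Section \ref{prel} fixes notation and proves two lemmas on lattices.

In Section \ref{sym}, we identify the obstruction to density with a finite-dimensional space $T$, stable under the Fourier transform, and prove Theorem \ref{qs}. The comparison of homogeneity degrees goes back to Harish-Chandra. For symmetric pairs it was developed in \cite{Se,JR,AG1,AG2}.

For pairs which are not quasi-split, homogeneity does not suffice. In Section \ref{fil}, we let the Bernstein centre of a general linear group act on $T$. We compute this action by a filtration modelled on those of the theta correspondence \cite{MVW} and on the removal of columns in \cite{KP}. This settles the types AIII and BDI.

Sections \ref{nil}--\ref{ger} deal with the types AII, CII and DIII. We deform nilpotent orbits to non-nilpotent ones, after finding the relations between nilpotent orbits in the coinvariants. These relations come from an invariance property, which is an instance of regularity in the sense of \cite{AG1} (see \cite{LXY} for the complex field). We prove it in Section \ref{swap}.

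In Section \ref{end}, we construct the counterexamples and complete the proof of Theorem \ref{main}.

\section{\textbf{Notation and preliminaries}}\label{prel}

\subsection{Functions and distributions}
Let $\mathcal O$ be the ring of integers of $F$, $\varpi$ a uniformiser and $\psi$ a nontrivial additive character. We often identify varieties with their $F$-points. For an $l$-space $X$ with an action of $H$, write $\CS(X)$ for the space of test functions and $M(X)$ for its $(H,\chi)$-coinvariants. The dual of $M(X)$ is the space of equivariant distributions.

We use Frobenius descent and localisation \cite{BZ} freely. In particular, if $\pi:X\to B$ is an invariant continuous map of $l$-spaces, then $M(X)$ is the space of compactly supported sections of a sheaf on $B$ with stalks $M(\pi^{-1}(b))$. Induction, denoted by $\mathrm{ind}$, is compact and unnormalised.

\subsection{Weights}
Let $U$ be a space of rank $u$ over a division $F$-algebra $D_0$. Denote by $|g|$ the module of $g\in GL(U)$ and by $\CZ(U)$ the Bernstein centre of $GL(U)$ \cite{BD}. For a multiset $z=\{s_1,\dots,s_u\}$, the character of \emph{weight} $z$ is the one by which $\CZ(U)$ acts on
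$$\mathrm{ind}_B^{GL(U)}\bigl(|\cdot|^{s_1+u}\otimes|\cdot|^{s_2+u-1}\otimes\dots\otimes|\cdot|^{s_u+1}\bigr).$$
Here $B$ stabilises a full flag, whose graded pieces are listed from the bottom. Write $[m;k]=\{m,\dots,m+k-1\}$. Taking the contragredient replaces each $s$ by $-u-1-s$.

Let $P$ stabilise a subspace $K$ of rank $k$. The centre acts on $\mathrm{ind}_P^{GL(U)}(|\cdot|^{u+m}\otimes\sigma)$ through a homomorphism $\CZ(U)\to\CZ(U/K)$, which pulls the weight $z'$ back to
\begin{equation}\label{wt}
[m;k]\cup z'.
\end{equation}
For $c\in\mathbb R$, let $P_c\in\CZ(U)$ be equal to $\prod_j(1-|\varpi_0|^{c-s_j})$ on the unramified principal component and to zero on the others, where $\varpi_0$ is a uniformiser of $D_0$. It vanishes at a real weight $z$ exactly when $c\in z$.

\subsection{Lattices}
In this subsection $D_0=F$. For a smooth representation $R$ of a product of general linear groups, $R^\circ$ denotes the subrepresentation generated by the vectors fixed by a maximal compact subgroup.

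\begin{lem}\label{tam}
Let $\CE=\CS(\Inj(I,U))$, where $\Inj$ denotes injective linear maps and $\dim I=r$. Let $\CE^\circ$ and $\CE^\bullet$ be the above subrepresentations for $GL(U)$ and $GL(I)$ respectively. Then $P_{-r}\in\CZ(I)$ maps $\CE^\bullet$ into $\CE^\circ$.
\end{lem}

\begin{proof}
Let $f\in\CE$ be fixed by $GL(L)$, where $L\subset I$ is a lattice. Its extension by zero is a function on $\Hom(L,\Lambda_2/\Lambda_1)$ for some lattices $\Lambda_1\subset\Lambda_2$ of $U$, and depends only on the image of $L$. By M\"obius inversion, it is a combination of characteristic functions of sets $\Hom(L,\Lambda)$. By Tamagawa's identity \cite{Ta}, $P_{-r}$ sends such a function to the characteristic function of the split injections $L\to\Lambda$. The latter lies in $\CE$ and is fixed by $GL(\Lambda)$.
\end{proof}

\begin{lem}[cf. \cite{HS}]\label{cyc}
Let $L\subset U$ be a lattice and $\Omega$ the space of alternating forms on $U$. Over the spherical Hecke algebra, $\CS(\Omega)^{GL(L)}$ is generated by the characteristic function of the forms integral on $L$. If $\dim U$ is even, the analogous module for nondegenerate forms is generated by the characteristic function of the forms unimodular on $L$.
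\end{lem}

\begin{proof}
Modulo integral forms, the $GL(L)$-orbit of $b\in\Omega$ is determined by the type $\mu\cup\mu$ of the finite symplectic module $L/L_b$, where $L_b=\{x\in L:b(x,L)\subset\mathcal O\}$. Let $n_\la(b)$ be the number of sublattices $L'\subset L$ of cotype $\la$ on which $b$ is integral. This is a Hecke translate of the first characteristic function.

If $n_\la(b)>0$, then $|\la|\ge|\mu|$. In case of equality, $L'/L_b$ is Lagrangian, so $L/L_b$ is an extension of two modules of type $\la$, and $\mu$ dominates $\la$. Also $n_\mu(b)>0$. By triangularity, the $n_\la$ span the invariant test functions on $\Omega$ modulo integral forms. Central translations then give the first assertion. For the second, count self-dual sublattices in the same way.
\end{proof}

\section{\textbf{Symmetric pairs}}\label{sym}

\subsection{General cases}
Let $\pi:\fs\to(\fs/\!/H)(F)$ be the quotient map and $\CN=\pi^{-1}(\pi(0))$ the nilpotent cone. It has finitely many $H$-orbits, so $M(\CN)$ is finite-dimensional. Fix a nondegenerate symmetric form $\langle\cdot,\cdot\rangle$ on $\fg$, invariant under $G$ and $\theta$. It defines the Fourier transform on $\fs$.

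For a semi-simple element $x$ of $\fs$ or of $G/H\subset G$, the pair $(G_x,H_x)$ is called a descendant, and the slice representation at $x$ is $\fs_x$. The element $x$ is regular if $\fs_x$ is central in $\fg_x$. Consider the following property of $(H,\fs,\chi)$.

\smallskip
(D) \emph{If the regular semi-simple orbital integrals of $f\in\CS(\fs)$ vanish above a neighbourhood of $\pi(0)$, then $f$ has zero image in $M(\CN)$.}
\smallskip

It says that the germs of orbital integrals attached to a basis of $M(\CN)$ are linearly independent. Hence it holds for a product if it holds for the factors, and it is insensitive to a trivial summand of $\fs$. By averaging, it holds for $H$ if it holds for the identity component. By localisation and the analytic Luna slice theorem \cite[Theorem 2.3.17]{AG1}, \emph{the density principle holds on $G/H$, or on $\fs$, if and only if all the corresponding descendants satisfy} (D).

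Let $e\in\CN$ belong to an $\mathfrak{sl}_2$-triple $(e,h,e^-)$ with $h\in\fh$ and $e^-\in\fs$, and let $\varphi:\mathbb G_m\to H$ have differential $h$. The \emph{defect} of $e$, or of its orbit $O$, is
$$\delta(e)=\tr(h|\fh_e)-\dim\fs=\dim\fs-\tr(2+h|\fs_e).$$
Write $k_j$ and $p_j$ for the dimensions of the $j$-eigenspaces of $h$ in $\fh$ and $\fs$. For $j\ge0$, the $j$-eigenspace in $\fh_e$ has dimension $k_j-p_{j+2}$. Hence
\begin{equation}\label{def}
\delta(e)=\sum_{j>0}j(k_j-p_j)-p_0-p_1.
\end{equation}

Define the dilation $\Delta f(X)=|\varpi|^{\dim\fs}f(\varpi^2X)$. We say that an eigenvalue of $\Delta$ has \emph{exponent} $\delta$ if its absolute value is $|\varpi|^{-\delta}$. On $O=H/H_e$, multiplication by $\varpi^2$ is right translation by $\varphi(\varpi)$. Thus $\Delta$ has exponent $\delta(O)$ on $M(O)$, a space of dimension at most one.

\begin{lem}\label{ext}
Let $\chi=1$, and let $O\subset\CN$ carry an invariant measure $\mu_O$. Suppose that for every orbit $O'=He'$ in the boundary of $O$, either $\delta(O')\ne\delta(O)$, or $H_{e'}$ has no nonzero smooth homomorphism to $\mathbb C$. Then $\mu_O$ extends to an invariant distribution on the closure of $O$.
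\end{lem}

\begin{proof}
We must show that the connecting map $H_1(H,\CS(\partial O))\to M(O)$ in smooth homology vanishes. This map commutes with $\Delta$. By Shapiro's lemma (see \cite[\S1]{BlD}), $H_1(H,\CS(O'))$ is the first homology of the reductive part of $H_{e'}$ with coefficients in a modulus character. The cocharacter attached to $e'$ centralises this reductive part, so $\Delta$ acts by a scalar of exponent $\delta(O')$. Under the second alternative, the modulus character is trivial and this homology vanishes. Filter $\partial O$ by orbits to conclude.
\end{proof}

Let $T\subset M(\fs)$ be the subspace of sections supported at $\pi(0)$. It injects into $M(\CN)$.

\begin{prop}\label{tors}
\textup{1)} If \textup{(D)} holds at all nonzero semi-simple points of $\fs$ and $T=0$, then \textup{(D)} holds for $\fs$.

\textup{2)} The space $T$ consists of the $\Delta$-finite vectors of $M(\fs)$. It is stable under the Fourier transform.

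\textup{3)} The exponents of $\Delta$ on $T$ are defects of nilpotent orbits, and their set is stable under $\delta\mapsto-\delta$.
\end{prop}

\begin{proof}
For 1), let $f$ be as in (D) and cut it off by a small neighbourhood of $\pi(0)$. Its class then lies in $T$.

For 2), $T$ is finite-dimensional and stable under $\Delta$. Conversely, a finite-dimensional $\Delta$-stable subspace has a compact support in $(\fs/\!/H)(F)$ which is invariant under dilation. This support is therefore contained in $\{\pi(0)\}$. The Fourier transform conjugates $\Delta$ into $\Delta^{-1}$. This proves 2), and 3) follows.
\end{proof}

\subsection{The case of quasi-split pairs}
For a self-dual representation $V$ of $\fh$ and a semi-simple element $y$ with real eigenvalues, let $\rho_V(y)$ be the sum of its positive eigenvalues on $V$. We use the following theorem of Benoist and Kobayashi \cite[Theorem 1.2 and (1.1)]{BK}. If $\fg$ is complex semi-simple, $\fh\subset\fg$ is reductive, and generic stabilisers in $\fg/\fh$ are abelian, then $\rho_\fh\le\rho_{\fg/\fh}$.

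\begin{lem}\label{neg}
Let $\fg\ne0$ be semi-simple and $\theta$ quasi-split, with reduced root system. Then $\delta(e)<0$ for all $e\in\CN$.
\end{lem}

\begin{proof}
We may work over $\mathbb C$. Put $\phi=\rho_\fs-\rho_\fh\ge0$. By \eqref{def}, $\delta(e)=-\phi(h)-p_0-p_1\le0$. Suppose that equality holds.

Then the centraliser $\fg_h$ lies in $\fh$. Also $k_1=p_1=0$, so $e$ is even. For small real $y$ in a Cartan subalgebra of $\fg_h$, we have
$$0\le\phi(h+y)+\phi(h-y)=-2\rho_{\fg_h}(y).$$
Thus $\fg_h$ is a Cartan subalgebra and $\phi$ vanishes near $h$. It follows that $e$ is principal in $\fg$, and that a root space lies in $\fs$ exactly when the root has odd height. On each simple factor, with exponents $m_i$, the vanishing of $\phi$ gives
$$0=\sum_{\alpha>0}(-1)^{\mathrm{ht}\,\alpha}\,\mathrm{ht}\,\alpha=\sum_i(-1)^{m_i}\lceil m_i/2\rceil.$$
Even exponents occur only in types $A$, $D_{2n+1}$ and $E_6$, and the sum is negative except in type $A_{2n}$. In that type $\fh=\mathfrak s(\mathfrak{gl}_{n+1}\times\mathfrak{gl}_n)$, whose restricted root system $BC_n$ is not reduced.
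\end{proof}

\begin{proof}[Proof of Theorem \ref{qs}]
Every semi-simple point of $\fs$ lies in a Cartan subspace, and every semi-simple point of $G/H$ lies in a maximal $\theta$-split torus. The descendants are therefore quasi-split, and their root systems are subsystems of the given one. It suffices to prove (D) for all such pairs and all $\chi$.

We argue by induction on $\dim\fg$. We may pass to identity components and discard the central part of $\fs$. Nonzero semi-simple points then have smaller descendants. By Lemma \ref{neg} and Proposition \ref{tors}.3), we have $T=0$. Now apply Proposition \ref{tors}.1).
\end{proof}

\subsection{The case of classical pairs}
From now on $\chi=1$. A classical pair is a product of pairs for which $A$ has no nonzero proper ideal stable under $*$ and $\theta$. For such a factor, we may replace $F$ by the field of central elements fixed by both involutions.

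The factors of group type, those of types AI and CI, and those of types AIII and BDI with two equal blocks are quasi-split with reduced root system. They satisfy (D) by the preceding proof. There remain AIII and BDI with unequal blocks, AII, CII and DIII.

A descendant of a classical pair is classical. At a nonzero eigenvalue of $x\in\fs$, or an eigenvalue other than $\pm1$ of $x\in G/H$, it has a factor of group type, AI or AII. At the other eigenvalues it has a smaller pair of the original kind. So if a pair has no factor in the list (a)--(d), neither have its descendants.

We shall prove (D) for all such pairs by induction on $\dim A$. \emph{In Sections \ref{fil}--\ref{ger} we assume it for the smaller ones.} By Proposition \ref{tors}.1), we must show that $T=0$.

\section{\textbf{A filtration by ranks}}\label{fil}

\subsection{General cases}
Let $U=\bigoplus_iU_i$ be a module over a product of division algebras. We call the indices \emph{colours} and put $u_i=\rk U_i$ and $G_U=\prod_iGL(U_i)$. Weights now have one component for each colour.

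We consider two types of $\pm$-hermitian forms on $U$, each relative to an involution of the algebra. A type pairs each colour $i$ with a colour $\bar i$. The module of $g\in G_U$ on the space of forms of this type is $\prod_i|g_i|^{-(u_{\bar i}+\kappa_i)}$. Here $\kappa_i=0$ if $\bar i\ne i$. Otherwise $\kappa_i$ is $1,\frac12,0,-\frac12,-1$ for symmetric, quaternionic skew-hermitian, hermitian, quaternionic hermitian and alternating forms respectively.

Let $b$ be a nondegenerate form of one type, with isometry group $H$. The symbols $\bar i$ and $\kappa$ will refer to this type. Let $b'=b(X\cdot,\cdot)$ be a form of the other type, with radical $K$, and put $k_i=\rk K_i$. For a family $m=(m_i)$ of real numbers, set
$$R(b',m)=\mathrm{ind}_{\mathrm{Stab}(b')}^{G_U}\prod_i\bigl|g|_{K_i}\bigr|^{u_i+m_i}.$$
In particular, $R(b',-u)$ is the space of test functions on the $G_U$-orbit of $b'$.

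The space $I=XU=K^\perp$ is dual to $U/K$ and has ranks $r_{\bar i}=u_i-k_i$. It carries the nondegenerate form dual to $b'$, whose isometry group we call $H'$. It also carries the form $b''=b|_I$. This is a situation of the same kind, with the two types exchanged and with $X$ replaced by $\pm X|_I$.

Let $\CE=\CS(\Inj(I,U))$, twisted by the character $\prod_i|g_{\bar i}|^{u_i+m_i}|h_i|^{u_i+m_i}$ of $(g,h)\in G_I\times H$. Dualising injections identifies $\CE$ with the representation of $G_U\times G_{U/K}$ induced from $\prod_i|\cdot|_{K_i}^{u_i+m_i}\otimes\CS(G_{U/K})$. Therefore
\begin{equation}\label{step}
\CE_{H'}=R(b',m),\qquad R(b',m)_H=(\CE_H)_{H'}.
\end{equation}
Moreover $\CZ(U)$ acts on $\CE$ through $\CZ(I)$. By \eqref{wt}, a weight $z'$ of $G_I$ pulls back to the weight $z$ with
\begin{equation}\label{rec}
z_i=[m_i;k_i]\cup z'_{\bar i}.
\end{equation}

\begin{lem}\label{mackey}
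Filter $\Inj(I,U)$ by the $G_I$-orbit of the induced form $b''$. The corresponding graded pieces of $\CE_H$ are quotients of $R(b'',m+\kappa)$.
\end{lem}

\begin{proof}
The map from $\Inj(I,U)$ to forms on $I$ is a submersion. By Witt's theorem, its nonempty fibres are $H$-orbits. Hence the stabiliser $H_I$ of $I$ in $H$ surjects onto $\mathrm{Stab}(b'')$. The $H$-coinvariants of a stratum are induced from the coinvariants of one fibre, which have dimension at most one.

When they are nonzero, $H_I$ acts on them by the twisting character times its module on the tangent space of the fibre. This tangent space is the kernel of the surjection from $\Hom(I,U)$ to forms on $I$. The resulting character is
$$\prod_i\bigl|h|_{I_i}\bigr|^{m_{\bar i}+r_{\bar i}+\kappa_i}\,\bigl|h|_{U_i}\bigr|^{u_i+m_i+r_i}.$$
Let $K'$ be the radical of $b''$. An element of $GL(K'_i)$ lifts to an isometry which acts contragrediently on a dual copy of $K'_i$ in $U_{\bar i}$. On it the exponent is
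$$(m_{\bar i}+r_{\bar i}+\kappa_i)+(u_i+m_i+r_i)-(u_i+m_{\bar i}+r_{\bar i})=r_i+m_i+\kappa_i.$$
On the isometry group of $I/K'$ the exponents are symmetric under $i\mapsto\bar i$, so the character is trivial there.
\end{proof}

In the applications, $X\mapsto b(X\cdot,\cdot)$ identifies $\fs$ with the space of all forms of the second type. Filter it by $G_U$-orbits and iterate \eqref{step} and Lemma \ref{mackey}, until $I=0$ or the operator becomes invertible. We obtain finitely many $H$-stable \emph{strata} of $\fs$, each contained in $\CN$ or disjoint from it. At each step, order the orbits so that each one precedes those in its boundary. Then order the strata lexicographically. The construction shows the following.

\smallskip
(F) \emph{The classes of functions supported on an initial union of strata form a $\CZ(U)$-submodule of $M(\fs)$. On the graded piece of a nilpotent stratum, $\CZ(U)$ acts by the character obtained by iterating \eqref{rec}, starting from $m=-u$ and replacing $m$ by $m+\kappa$ at each step.}
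\smallskip

The same description applies to $R(b',m)_H$ at any intermediate step.

\subsection{The case of types AIII and BDI}
The involution is conjugation by an element $\varepsilon$ with central square. Since the blocks are unequal, $\varepsilon$ has nonzero reduced trace, and we can normalise it so that $\varepsilon^2=1$ and $\varepsilon^*=\varepsilon$. Thus
$$H=U(V)\times U(W),\qquad\fs=\Hom(W,V),$$
where $V$ and $W$ are nondegenerate of ranks $p>q\ge1$. They are symmetric, quaternionic skew-hermitian or hermitian spaces, or free hermitian modules over $D_0\times D_0^{\mathrm{op}}$. The last case gives $H=GL_p(D_0)\times GL_q(D_0)$. The preceding subsection applies to $U=V\oplus W$, and all $\kappa_i$ are nonnegative at every step.

\begin{prop}\label{grass}
In this case $T=0$.
\end{prop}

\begin{proof}
The action of $\CZ(W)$ on $M(\fs)$ commutes with $\Delta$, so it preserves $T$. Suppose that $T\ne0$, and let $v\in T$ be an eigenvector.

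\emph{Step 1.} Consider the graded piece of (F) in which $v$ has nonzero image. Multiplication by a function on $(\fs/\!/H)(F)$ equal to one near $\pi(0)$ does not change $v$. So this piece belongs to a nilpotent stratum. Hence the eigencharacter of $v$ has a real weight $z$, and every element of $z$ is at least $-p$.

\emph{Step 2.} We claim that $-q$ occurs in $z$, in some colour of $W$. Suppose not, and let $\zeta$ be the product of the elements $P_{-q}$ over the colours of $W$. Then $\zeta(z)\ne0$. By \eqref{wt}, $\zeta$ kills each non-injective rank stratum of $\CS(\fs)$. A power of $\zeta$ therefore maps $\CS(\fs)$ into $\CS(\Inj(W,V))$, commuting with $H$ and $\Delta$. Thus $v$ is the image of a $\Delta$-finite vector $\tilde v\in M(\Inj(W,V))$.

By Witt's theorem, $x\mapsto x^*x$ identifies $M(\Inj(W,V))$ with $\CS(\mathcal U)_{U(W)}$. Here $\mathcal U$ is an open invariant cone in the space $\fs_W$ of self-adjoint operators on $W$. This space is of type AI or of group type, so it satisfies (D). Let $\CN_W$ be its nilpotent cone. As in Proposition \ref{tors}, $\tilde v$ is supported above the origin. By (D), its image in $M(\CN_W)$ is zero.

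It remains to see that $M(\mathcal U\cap\CN_W)\to M(\CN_W)$ is injective. For this it suffices that every nilpotent orbit of $\fs_W$ have an invariant measure which extends invariantly to its closure. In group type this is the theorem of Deligne and Ranga Rao \cite{Ra}. In type AI, the reductive parts of the stabilisers are products of full isometry groups of symmetric or quaternionic skew-hermitian spaces. These have no nonzero smooth homomorphism to $\mathbb C$, so Lemma \ref{ext} applies. Hence $\tilde v=0$, a contradiction.

\emph{Step 3.} The Fourier transform carries the action of $g\in GL(W)$ to $|g|^{-p}$ times the action of $(g^*)^{-1}$. So $\hat v\in T$ is an eigenvector whose weight is obtained from $z$ by $s\mapsto-p-q-1-s$, up to a permutation of the colours. By Step 2 this weight contains $-p-1$. This contradicts Step 1 for $\hat v$.
\end{proof}

\section{\textbf{Nilpotent orbits in types CII and DIII}}\label{nil}

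Over $\bar F$, write $U=U_+\oplus U_-$. In type CII, $U$ is symplectic and the summands are orthogonal, of dimensions $2p\ge2q$. We put $a=p-q$. In type DIII, $U$ is orthogonal and the summands are Lagrangian, of dimension $n$. We put $a=0$. In both types, $H$ is the group of graded isometries and $\fs$ is the space of odd skew-adjoint operators.

The pair is \emph{split} if this description holds over $F$. The other forms are those of the families (a)--(d), without the restrictions on the rank.

\subsection{Rows and defects}
We recall the classification of nilpotent orbits (see \cite{Oh}). A nilpotent $e$ decomposes $U$ into orthogonal \emph{rows}. Each row consists of two Jordan blocks of the same length $\la_i$. Rows of odd length in type CII, and of even length in type DIII, have both generators in $U_{\ep_i}$ for a sign $\ep_i$. The other rows are \emph{neutral}. They have generators of opposite colours, and we put $\ep_i=0$. In type CII we have $\sum\ep_i=a$.

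Order the rows by decreasing length and call $\la=(\la_i)$ the \emph{shape}. Put
$$c_j=\#\{i:\la_i\ge j\},\qquad\tau_j=a-\sum_{\la_i\ge j}\ep_i.$$
The rows and their signs determine the geometric orbit. So do the ranks of the powers of $e$ on the two colours.

For the split form and for the quaternionic form of CII, rational orbits are determined by geometric ones, since alternating and quaternionic hermitian forms are classified by rank. The same holds for semi-simple orbits. For the forms (c) and (d), the neutral rows of each length are even in number.

The defect is computed by applying the Clebsch-Gordan rule to $\fg=\mathrm{Sym}^2U$ or $\Lambda^2U$, as in \cite{AG2}. It is the sum of the following contributions.
\begin{equation}\label{tab}
\begin{array}{c|ccc}
&\text{signed row}&\text{neutral row}&\text{two rows of lengths }A\ge B\\\hline
\text{CII}&\frac12(\la^2-1)&\frac12\la^2-\la&-2B+2\ep\ep'A\\[2pt]
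\text{DIII}&\frac12\la^2-2\la&\frac12(\la-1)^2&-2B-2\ep\ep'B
\end{array}
\end{equation}
We have $\dim\fg_e=2\sum c_j^2\pm\#\{i:\la_i\text{ odd}\}$, with the upper sign in type CII. Hence
\begin{equation}\label{dform}
\delta(e)=\tfrac12\sum_i\la_i^2-\tfrac12\dim\fg_e+\sum_{j\ge1}(a^2-\tau_j^2).
\end{equation}
The sum of the first two terms increases strictly with $\la$ in the dominance order.

A neutral row of length $l$ gives a one-parameter subgroup of $H_e$, acting on its two blocks by $t$ and $t^{-1}$. The highest weight vectors in a tensor product of two blocks alternate in parity. It follows that this subgroup acts on $\fh_e$ with determinant $t^{\pm2\tau_l}$. So, for the split and quaternionic forms, an orbit carries an invariant measure if and only if $\tau_l=0$ for every neutral length $l$.

Call a shape \emph{rigid} if every length from $1$ to $\la_1$ occurs.

\begin{lem}\label{rigid}
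Let $\fs\ne0$. For the split and quaternionic forms, a rigid shape has at most one orbit $O$ with an invariant measure. We have $\delta(O)<0$, and $\mu_O$ extends invariantly to the closure of $O$.
\end{lem}

\begin{proof}
Put $k=\la_1$. The criterion above forces $\tau_j=0$ for all $j\le k$, which determines $O$. The last term of \eqref{dform} is then $a^2k$, the largest value it can take on the closure of $O$. So boundary orbits have smaller defect, and Lemma \ref{ext} applies.

If $k=1$, then $\delta=-\dim\fs$. Let $k\ge2$ and put $n_l=c_l-c_{l+1}\ge1$. Note that $\sum\la_i^2=\sum(2j-1)c_j$. In type CII we have $|a|\le c_k$, so $c_j^2-a^2\ge(k-j)(c_j+c_k)$. This gives
$$-\delta\ge\sum_{l<k}n_l\,l\,(k-l-\tfrac12)+\tfrac12n_k\,k(k-2)>0.$$
In type DIII we have $c_j^2\ge(k+1-j)c_j$, which gives $-\delta\ge\sum_{l\le k}n_l\bigl(l(k-l+\frac12)-\frac12\bigr)>0$.
\end{proof}

\subsection{Small ranks}\label{small}
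By \eqref{dform}, the defects in type DIII are all equal to $-2$ for $n=2$, and lie in $\{-6,-4,2\}$ for $n=3$. For the quaternionic form of CII with $p=q\le2$, all rational orbits have negative defect. In these cases $T=0$ by Proposition \ref{tors}.3). Among the pairs of types CII and DIII outside (a)--(d), there remain the split forms and the quaternionic form of CII with $q\le2$.

\section{\textbf{Invariance under the exchange of colours}}\label{swap}

Let $a=0$, and let $\sigma$ be an isometry of $U$ exchanging $U_+$ and $U_-$. It reverses the signs of all rows. It preserves each regular semi-simple orbit together with its measure. So (D) for a pair and its descendants implies that invariant distributions are $\sigma$-invariant. This covers the quaternionic cases $p=q\le2$. For the split forms we need the invariance before knowing (D).

\begin{prop}\label{inv}
For a split pair of type CII or DIII with $a=0$, every $H$-invariant distribution on $\fs$ is $\sigma$-invariant.
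\end{prop}

Suppose that $\xi\ne0$ is invariant and $\sigma\xi=-\xi$. By the induction hypothesis, $f-\sigma f$ has its class in $T$ for every $f$. So $\xi$ is supported on $\CN$, and the same holds for $\hat\xi$. Both are then supported on the zero set of the quadratic form of $\fs$. Since $N=\dim\fs$ is even, $SL_2(F)$ acts on $\CS(\fs)$ by the Weil representation $\omega$, and $\xi$ is fixed by both unipotent subgroups. Hence $\xi$ is fixed by $SL_2(F)$. In particular, every orbit open in its support has defect zero.

\subsection{A condition on the support}
\begin{lem}\label{transport}
Let $O=He$ be open in the support of $\xi$. Then $\ep_i\tau_{\la_i}\le0$ for every row of $e$.
\end{lem}

\begin{proof}
\emph{Step 1: asymptotics.} For $z=(x,y)\in\fs^2$, put $W(z)\phi(X)=\psi(\langle y,X-x/2\rangle)\phi(X-x)$. Let $u_1\in SL_2(F)$ act on $\fs^2$ by $(x,y)\mapsto(x+y,y)$. When the limit exists, define
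$$L_z(\phi)=\lim_{t\to\infty}|t|^{\dim O-N/2}\,\xi(W(tz)\phi),$$
where $t$ runs over squares. If $g$ is a symplectic transformation whose Weil operator preserves $\xi$, then $L_{gz}\circ\omega(g)=L_z$. If $x$ is outside the support of $\xi$, then $L_z=0$.

Let $x\in O$ and $[x,y]=0$. Then $\langle x,y\rangle=0$. Rescale by $t$ and parametrise $O$ near $x$ by $\mathrm{Ad}(\exp(Z/t))x$. The integrand is independent of $t$ for $t$ large, and we obtain
$$L_z(\phi)=c\int_{\fh/\fh_x}\phi([Z,x])\,\psi\bigl(-\tfrac12\langle[Z,y],[Z,x]\rangle\bigr)\,dZ,\qquad c\ne0.$$
This distribution is fixed by $W(\Lambda_z)$, where $\Lambda_z$ is the Lagrangian subspace
$$\{([Z,x],[Z,y]+w):Z\in\fh,\ w\in\fs_x\}.$$

It follows that $x+y$ is nilpotent whenever $y\in\fs_x$. Thus the triple of $e$ centralises no nonzero element of $\fs$ (cf. \cite{Ai}).

\emph{Step 2: a trace identity.} Write $e=e_0+e_1$, where $e_0$ consists of the first few rows and $e_1$ of the others. Let $h_0,h_1$ and $\varphi_0,\varphi_1$ be the corresponding neutral elements and cocharacters. Since $u_1(e_1,e_0)=(e,e_0)$, the distribution $L=L_{(e_1,e_0)}$ exists and is nonzero. It is fixed by $W(u_1^{-1}\Lambda_{(e,e_0)})$. So it is the product of a function of absolute value one and a Haar measure on the first projection of this Lagrangian, which is
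$$\fl=[\fh,e_1]+\fs_e.$$
The linear map $s^2\,\mathrm{Ad}(\varphi_0(s)\varphi_1(s)^{-1})$ of $\fs$, acting unitarily on functions, preserves $\xi$. The induced symplectic map fixes $(e_1,e_0)$. So it preserves $L$, and therefore
\begin{equation}\label{trid}
\tr(2+h_0-h_1\mid\fl)-N=0.
\end{equation}

Decompose $\fg=\fg^0\oplus\fg^1\oplus(U^0\otimes U^1)$ according to $e=e_0+e_1$. In $\fg^0$, the space $\fl$ is the centraliser of $e_0$ in $\fs^0$, and it contributes $-\delta(e_0)$ to \eqref{trid}. In $\fg^1$ it is $[\fh^1,e_1]$, by Step 1, and it contributes $\delta(e_1)$.

Now take Jordan blocks $J\subset U^0$ and $J'\subset U^1$ of lengths $A\ge B$. Modulo $J\otimes e_1J'$, the kernel of $e$ in $J\otimes J'$ is spanned by the product $v$ of the highest vector of $J$ and the lowest vector of $J'$. A complement of $\fl$ is therefore the part lying in $\fs$ of a string of $A-1$ vectors of alternating parity, with weights $B-A+2,B-A+4,\dots,A+B-2$.

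For a pair of rows, $h_0-h_1$ has trace zero on the corresponding part of $\fs$. So each of its four pairs of blocks contributes $\dim(\fs\cap J\otimes J')$ minus the sum of the weights in this complement. If one row is neutral, the total is $2B$. If both are signed, then $v\in\fs$ exactly when $\ep\ne\ep'$. For $v\in\fs$ and $v\notin\fs$ respectively, a pair of blocks contributes $\frac12(B+A)$ and $\frac12(B-A)$ in type CII, and $B$ and $0$ in type DIII. In all cases, a pair of rows contributes $2B-2\ep\ep'A$ in type CII and $2B-2\ep\ep'B$ in type DIII.

Add the equation $\delta(e)=0$, using \eqref{tab}. We obtain $\delta(e_1)=0$ in type CII, and $\delta(e_1)=2\sum\ep\ep'B$ in type DIII, where the sum runs over pairs formed by a row of $e_0$ and a row of $e_1$.

\emph{Step 3: the inequality.} Put $s_i=\ep_1+\dots+\ep_i$ and $N_i=\sum_{k>i}\la_k$. Let $\nu=1$ in type CII and $\nu=0$ in type DIII. Subtracting the equations for two consecutive choices of $e_0$ gives
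$$4N_i+\nu=\begin{cases}\la_i^2-4\ep_is_i\la_i&\text{if the row }i\text{ is signed},\\(\la_i-1)^2&\text{if it is neutral}.\end{cases}$$
Reorder the rows so that a given signed row $i$ is the last of its length. Then $s_i=-\tau_{\la_i}$. Suppose that $\ep_is_i=-s<0$, so that $4N_i+\nu=\la_i^2+4s\la_i$. There is then a next row, of length $l<\la_i$. Its equation shows that $4N_i+\nu$ is either $(l+1)^2$ or $l^2-4\ep_{i+1}s_il$. Both are smaller than $\la_i^2+4s\la_i$, a contradiction.
\end{proof}

\subsection{Spherical vectors}
Apply Section \ref{fil} with the colours $\pm$. Two kinds of steps alternate. At an \emph{orthogonal} step, $b$ is alternating on each colour and $\kappa=-1$. At a \emph{dual} step, $b$ puts the colours in duality and $\kappa=0$. Since $a=0$, the number $m_+=m_-$ is independent of the colour, and it does not increase. The kernel dimensions $k_\pm$ do not increase either.

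We specify the order of the strata. At an orthogonal step with $k_+\ne k_-$, we order the forms $b''$ first by increasing corank in the colour where $k$ is smaller. The nilpotent strata are orbits. Let $O$ be the first one which meets the support of $\xi$. It is open in that support.

Consider an orthogonal step on the way to $O$. The corank of $b''$ in the colour $i$ is $k_i$ minus the number of Jordan blocks of that colour which have length one at this step. These blocks come from signed rows of $O$. Lemma \ref{transport} says exactly that:
\begin{equation}\label{nodrop}
\text{if }k_i<k_{-i},\text{ then }b''\text{ has corank }k_i\text{ in the colour }i.
\end{equation}

\begin{lem}\label{sph}
The distribution $\xi$ does not vanish on $\CS(\fs)^\circ$, taken with respect to $G_U$.
\end{lem}

\begin{proof}
We prove the following by descending induction along the steps leading to $O$. \emph{An $H$-invariant form $\ell$ on $R(b',m)$, which vanishes on the strata preceding $O$ but not on $O$, is nonzero on $R(b',m)^\circ$.} This is trivial when $U=0$. At the first step it gives the lemma, since vectors fixed by a compact group lift from subquotients.

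By \eqref{step}, view $\ell$ as an $H\times H'$-invariant form on $\CE=\CE_+\otimes\CE_-$. Here $\CE_i$ is a representation of $GL(U_i)\times GL(I_{\bar i})$. Use the notation $\circ$ and $\bullet$ of Lemma \ref{tam}. By Lemma \ref{mackey} and the induction hypothesis, $\ell$ is nonzero on $\CE_+^\bullet\otimes\CE_-^\bullet$. By (F), the same holds for $\zeta\ell$ whenever $\zeta\in\CZ(I)$ is nonzero at the weight $z'$ attached to $O$. We must show that $\ell$ is nonzero on $\CE_+^\circ\otimes\CE_-^\circ$.

Taking the twist of $\CE$ into account, Lemma \ref{tam} says that $P_{m+k_i}\in\CZ(I_{\bar i})$ maps $\CE_i^\bullet$ into $\CE_i^\circ$. If $k_i\ge k_{-i}$, then \eqref{rec} shows that all elements of $z'$ are smaller than $m+k_i$. So $P_{m+k_i}(z')\ne0$. Thus we may replace $\bullet$ by $\circ$ in each colour where $k_i$ is maximal. This finishes the step if $k_+=k_-$.

Suppose that $k_+>k_-$, the other case being symmetric. We know that $\ell$ is nonzero on $\CE_+^\circ\otimes\CE_-^\bullet$.

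At a dual step, $H$ is a general linear group embedded diagonally. By invariance, $\ell$ is nonzero on some $\phi_+\otimes\phi_-$ with $\phi_+$ fixed by a maximal compact subgroup of $H$. Averaging $\phi_-$ over this subgroup finishes the step.

At an orthogonal step, $H=H_+\times H_-$. The space $(\CE_-)_{H_-}$ is, up to a twist, the space of test functions on the alternating forms on $I_-$ of corank at most $k_-$. By \eqref{nodrop} and our choice of order, $\ell$ factors through the restriction to the closed stratum of corank $k_-$. Call the resulting quotient $J$. It suffices to show that the image of $\CE_-^\circ$ in $J$ contains $J^\circ$.

Take a lattice $L\subset I_-$ and a self-dual lattice $\Lambda\subset U_-$. The characteristic function of the split injections $L\to\Lambda$ lies in $\CE_-^\circ$. Its image in $J$ is nonzero and is supported on a single $GL(L)$-orbit. This orbit consists of the forms which are unimodular on $L$ modulo their radical. By the Iwasawa decomposition, $J^{GL(L)}$ is the second module of Lemma \ref{cyc} for the quotient by the radical. The Hecke algebra of $GL(I_-)$ acts on it through that of this quotient. This homomorphism is surjective, because on Satake transforms it specialises $k_-$ variables to nonzero constants. So our function generates $J^{GL(L)}$, as required.
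\end{proof}

\begin{proof}[Proof of Proposition \ref{inv}]
Let $K=K_+\times K_-$ be the stabiliser in $G_U$ of a graded self-dual lattice, and choose $\sigma$ preserving this lattice.

In type CII, the $K$-orbits on $\fs=\Hom(U_-,U_+)$ are described by elementary divisors. So $K$-fixed functions are $\sigma$-invariant, and $\xi$ kills them. For such a function $\phi$, the function $g\mapsto\xi(g\phi)$ on $H\backslash G_U/K$ then pairs to zero with all Hecke translates of the characteristic function of $H\backslash HK$. By Lemma \ref{cyc} it vanishes identically.

In type DIII, $\fs=\Omega\times\Omega$, the group $H$ acts by $(g,{}^tg^{-1})$, and $\sigma$ exchanges the factors. By Lemma \ref{cyc}, the $K$-fixed functions are spanned by functions $T_1\phi\otimes T_2\phi$, where $\phi$ is the generator and $T_1,T_2$ are Hecke operators. Transposition fixes Hecke operators, so $\xi(T_1\phi\otimes T_2\phi)=\xi(T_1T_2\phi\otimes\phi)$. This is symmetric in $T_1$ and $T_2$, hence zero. By $H$-invariance and averaging over $K_-$, $\xi$ kills all translates of such functions.

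In both cases this contradicts Lemma \ref{sph}.
\end{proof}

\section{\textbf{Linear independence of germs}}\label{ger}

For a nilpotent orbit $O$, fix $e_O\in O$ and a \emph{bump function} $f_O\ge0$ with $f_O(e_O)>0$. We take its support small enough for the semicontinuity statements below.

\subsection{The case of type AII}
After discarding the centre, $\fs$ is the space of traceless self-adjoint operators on an alternating or quaternionic hermitian space, and $H$ is the isometry group. We may assume $\fs\ne0$. Orbits are determined by Jordan types. The nilpotent ones correspond to partitions $\la$, and their bump functions $f_\la$ span $M(\CN)$.

Let $v=\sum c_\la f_\la$ represent a nonzero element of $T$. Choose $\la$ minimal in the dominance order with $c_\la\ne0$, and suppose that $\la_1\ge2$. Choose distinct $a_1,\dots,a_{\la_1}\in F$ with $\sum_i\sum_{j\le\la_i}a_j=0$. Deform each block $F[x]/(x^{l})$ of $e_O$ to $F[x]/(\prod_{j\le l}(x-ta_j))$, equipped with the symmetric form given by the coefficient of $x^{l-1}$ in a product. For small $t$ these forms are isometric to the one at $t=0$, by maps tending to the identity. We obtain nonzero semi-simple elements $X_t\in\fs$ tending to $e_O$.

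By semicontinuity of the ranks of the operators $\prod_{j\le l}(X-ta_j)$, the closed orbit of $X_t$ meets the support of $f_\mu$, for small $t$, only if $\mu\le\la$. So the integral of $v$ over this orbit is a positive multiple of $c_\la$. This contradicts the fact that $v$ represents an element of $T$.

Hence $\la=(1,\dots,1)$, and evaluation at $0$ is injective on $T$. The only possible exponent on $T$ is then $-\dim\fs$. So $T=0$ by Proposition \ref{tors}.3).

\subsection{The case of types CII and DIII}
We treat the pairs left over in Section \ref{small}. Shapes are now ordered lexicographically, which refines dominance. Call an orbit \emph{good} if it carries an invariant measure and $\tau_j\ge0$ for all $j$.

\begin{lem}\label{good}
Let $\xi\ne0$ be an invariant distribution on $\CN$, and let $\la$ be the greatest shape in its support. Then the support contains a good orbit of shape $\la$.
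\end{lem}

\begin{proof}
We first explain how to remove a row (cf. \cite{KP,Oh}). Let $\xi$ be equivariant for some character and supported on $\{X^l=0\}$. Write $U=U^0\oplus U^1$, where $U^0$ carries a single row $e_0$ of length $l$. In the quaternionic case, we take two rows if they are neutral. The Slodowy slice $\Sigma=e_0+\fs_{e_0^-}$ is everywhere transverse to the orbits, so $\xi$ restricts to $\Sigma$.

We claim that $\Sigma\cap\{X^l=0\}\subset e_0+\fs^1$. Let $X$ lie in this intersection, and let $u$ run over the lowest weight vectors of $U^0$. The vectors $X^ju$ with $j<l$ lie in $U^0$ and span it. The equation $X^lu=0$ then shows that $X$ preserves $U^0$, and hence $U^1$. The restriction of $X$ to $U^0$ lies in the slice at $e_0$ and has $l$-th power zero. So it equals $e_0$.

We thus obtain a distribution $\xi^1$ on $\fs^1$ with support $\{X:e_0+X\in\mathrm{Supp}\,\xi\}$. It is $H^1$-equivariant. Its character differs from the given one by the module of $H^1$ on $\fs_{e_0^-}/\fs^1$. This module is trivial in type CII. In type DIII it is $|\det|^{2\ep}$ on $H^1=GL(U^1_+)$, where $\ep$ is the sign of the row.

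Now take an orbit of shape $\la$ in the support of our invariant distribution. Since $\la$ is greatest, we can remove its rows one after another. Suppose that $\ep_1+\dots+\ep_i=a$ for some $i\ge0$. After removing $i$ rows, we have an invariant distribution on a pair with $a=0$. It is $\sigma$-invariant by Section \ref{swap}. So the orbit obtained by reversing the signs of all later rows also lies in the support.

Make this reversal each time the sequence $a-\ep_1-\dots-\ep_i$ is about to become negative. We reach an orbit with all $\tau_j\ge0$. It is open in the support, so it carries an invariant measure.
\end{proof}

By duality, Lemma \ref{good} has two consequences. The bump functions of good orbits span $M(\CN)$. Moreover, suppose that $f$ vanishes on the shapes smaller than $\la$ and on the orbits of shape $\la$ which are not good. Then, in $M(\CN)$,
\begin{equation}\label{tri}
f\equiv\sum_{O\text{ good of shape }\la}\frac{\mu_O(f)}{\mu_O(f_O)}\,f_O
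\end{equation}
modulo the span of the good bump functions of greater shapes.

\begin{prop}\label{basis}
The bump functions of good orbits form a basis of $M(\CN)$, and $T=0$.
\end{prop}

\begin{proof}
We use induction, the case $\fs=0$ being trivial. Let $\widetilde M$ be the vector space freely generated by the good bump functions. By \eqref{tri}, $\Delta$ lifts to an operator on $\widetilde M$. This lift sends $f_O$ to a multiple of itself, of exponent $\delta(O)$, plus terms of greater shapes.

Let $f=\sum c_Of_O$ be an eigenvector of the lift whose image in $M(\CN)$ lies in $T$. Let $\la$ be the smallest shape occurring in $f$. The orbits of shape $\la$ occurring in $f$ all have the same defect. \emph{We claim that $\la$ is rigid.}

Suppose instead that $\la_r-\la_{r+1}\ge2$ for some $r$, where $\la_{r+1}$ may be zero. For an orbit $O$ of shape $\la$, let $O'$ be the orbit of a smaller pair $\fs'$ obtained by shortening the first $r$ rows by two. Let $\la'$ be its shape. The sequence $(\tau_j)$ of $O'$ is that of $O$ with the two equal terms $j=\la_r-1,\la_r$ deleted. So $O'$ is good if $O$ is. By \eqref{dform} and the inequalities $\tau_j\ge0$, a good orbit $O$ is determined by $O'$ and $\delta(O)$.

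For small $t\in F^\times$, consider the closed set $Y_t$ of those $X\in\fs$ which are the sum of an operator of square $t$ on a subspace of dimension $4r$ and a nilpotent operator $X'$ on its orthogonal complement. Frobenius descent gives an isomorphism $M(Y_t)\simeq M(\CN')$. It comes from a map on functions which preserves positivity. The class of $f$ in $M(Y_t)$ is zero, because $f$ represents an element of $T$.

If $X\in Y_t$ lies in the support of the bump function at $e$, then on each colour
$$\rk X'^j=\rk X^j(X^2-t)\ge\rk e^{j+2},\qquad\rk X'^j=\rk X^j-2r\ge\rk e^j-2r.$$
These inequalities say that adding two to the first $r$ parts of the shape of $X'$ gives a shape dominating that of $e$. So bump functions of shapes greater than $\la$ descend to functions vanishing on all shapes up to $\la'$. If $e\in O$ has shape $\la$, the greater of the two lower bounds is the rank of the $j$-th power of an element of $O'$. So $f_O$ descends to a function vanishing on every orbit of shape at most $\la'$ other than $O'$.

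This function is not identically zero on $O'$. To see this, deform the blocks $F[x]/(x^l)$ in the first $r$ rows of $e_O$ to $F[x]/(x^{l-2}(x^2-t))$. For a signed row, use the form given by the coefficient of $x^{l-1}$ in $u(-x)v(x)$. For a neutral row, deform one block and its dual. As in type AII, this gives elements of $Y_t$ tending to $e_O$, with nilpotent part in $O'$.

Hence the descent of $f$ satisfies the hypothesis of \eqref{tri} for $\la'$. Its coefficient at $O'$ is a positive multiple of $c_O$. By the induction hypothesis its class is nonzero. This contradiction proves the claim.

By Lemma \ref{rigid}, only one orbit $O$ of shape $\la$ occurs in $f$, and the extension of $\mu_O$ is nonzero on $f$. Thus the kernel of $\widetilde M\to M(\CN)$ contains no eigenvector, so it is zero. Every exponent on $T$ is the defect of a rigid orbit, hence negative. So $T=0$ by Proposition \ref{tors}.3).
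\end{proof}

\section{\textbf{Counterexamples and end of the proof}}\label{end}

\begin{prop}\label{fail}
Property \textup{(D)} fails for the smallest member of each family \textup{(a)--(d)}.
\end{prop}

\begin{proof}
In these four cases, the regular semi-simple stabilisers are forms of powers of $SL_2$. Their first Galois cohomology is trivial by Kneser's theorem. So the regular semi-simple $H(F)$-orbits are determined by their invariants.

We shall find a nilpotent orbit $O$ of defect zero, carrying an invariant measure, and an automorphism $\sigma$ of $\fs$ such that:
\begin{itemize}
\item $\sigma$ normalises $H(F)$, its square comes from $H(F)$, and it fixes the invariants;
\item $\sigma O\ne O$;
\item every rational orbit in the boundary of $O$ has negative defect.
\end{itemize}
Then $f_O-\sigma f_O$ has vanishing regular semi-simple orbital integrals. On the other hand, $\mu_O$ extends by Lemma \ref{ext}, and the extension is nonzero on this function.

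\emph{Case \textup{(a)}, $n=1$.} Here $SL_2(E)$ acts on hermitian matrices of size two. The nonzero singular matrices form two orbits, distinguished by the class of a nonzero diagonal entry modulo norms. Each has defect zero, and its boundary is $\{0\}$. For $c\in F^\times$ not a norm, let $\sigma$ multiply the two diagonal entries by $c$ and $c^{-1}$.

\emph{Case \textup{(b)}, $n=4$.} Here $\fs$ is the space of antilinear skew operators on a hermitian space $E^4$. This space is the orthogonal sum of a line and of a multiple of the hermitian extension of a split ternary quadratic form. A regular nilpotent of that ternary form, composed with conjugation, gives an element $e$ of shape $(3,1)$. It has defect zero. The smaller shapes are dominated by $(2,2)$, so their defects are at most $-4$ by \eqref{dform}.

The stabiliser $H_e$ has reductive part $U_1\times U_1$, in which the central subgroup $\mu_2$ embeds diagonally. Let $c\in H^1(F,\mu_2)$ be the class of a non-norm. Its image in $H^1(F,H)$ is trivial, because $\mu_2$ lies in a regular semi-simple stabiliser. So $c$ is the coboundary of some $\sigma\in(H/\mu_2)(F)$. Its image in $H^1(F,H_e)$ is nontrivial, so $\sigma$ moves the orbit of $e$.

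\emph{Case \textup{(c)}, $n=2$.} Let $O$ consist of a single positive row of length $4$, and let $\sigma$ exchange the colours. Then $\delta(O)=0$. The shape $(3,1)$ is not rational, since its neutral rows have multiplicity one. The other smaller shapes have defect at most $-4$.

\emph{Case \textup{(d)}, $p=q=3$.} Let $O$ have a positive row of length $5$ and a negative row of length $1$, and let $\sigma$ exchange the colours. By \eqref{tab}, $\delta(O)=12-2-10=0$. No shape with a row of length $4$ is rational. The other smaller shapes are dominated by $(3,3)$, and have defect at most $-4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that no factor belongs to (a)--(d). The proof of Theorem \ref{qs}, Proposition \ref{grass}, Section \ref{small} and Section \ref{ger} complete the induction set up in Section \ref{sym}. Hence all descendants satisfy (D), and the density principle holds on $(G/H)(F)$ and on $\fs(F)$.

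Conversely, suppose that some factor belongs to one of the four families. Its underlying space has a nondegenerate $\theta$-stable summand on which the pair is the smallest member of that family. Let $x$ act by $-1$ on this summand and by $1$ elsewhere. Over $\bar F$ we have $x=g\theta(g)^{-1}$, where $g$ exchanges the colours of the summand. So $x\in(G/H)(F)$. The descendant at $x$ is the product of that smallest member and another pair. By Proposition \ref{fail} it does not satisfy (D), and the density principle fails on $(G/H)(F)$.
\end{proof}

\begin{remark}\label{sl3}
The same argument shows that Theorem \ref{qs} needs the hypothesis on the root system. For $(SL_3,GL_2)$, the group $H(F)$ acts on $\fs=F^2\oplus(F^2)^*$ through the matrices whose determinant is a cube. Let $\sigma\in GL_2(F)$ have a determinant which is not a cube. It preserves the regular semi-simple orbits and their measures, but it moves the regular nilpotent orbits. These have defect zero, while the other nilpotent orbits have defect $-3$ or $-4$.
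\end{remark}

\end{document}
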